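\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PR}{\mathbb P}
\newcommand{\ER}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Robin Hood hashing: From parking functions to polynomial probing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m=(1-\eps)n$ cars park on a circle of $n$ spots. A car that prefers spot $h$ tries $h,h+1,h+4,h+9,\dots$, and when two cars want the same spot, the one that has travelled farther keeps it. This is quadratic probing with the Robin Hood rule. Hu, Kuszmaul, Liang, Walzer, Yu and Zhou analyzed a randomized substitute for this scheme and left the deterministic one open.

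We prove that, up to a lower order error, the distance travelled by a car equals the queue length of the ordinary parking function with the same preferences. The result holds for every $m<n$, for polynomial offsets of any degree, and for the offsets $\lfloor j^d\rfloor$.

We deduce the limit law and the exact asymptotic mean of the search cost. For quadratic probing, successful and unsuccessful searches both take $(1+o(1))\sqrt{\pi/(8\eps)}$ expected probes when $n^{-1/2}\ll\eps\ll1$, and $(1+o(1))\Gamma(5/4)(n/2)^{1/4}$ when $\eps\ll n^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Parking functions came out of the analysis of linear probing, the hashing scheme in which a key walks from its preferred slot to the next free one (Konheim and Weiss, \cite{KW}; Knuth, \cite[Section 6.4]{Knuth}). To avoid the long runs of occupied slots that this creates, Maurer \cite{Maurer} proposed in 1968 to let the key jump by square offsets. Another classical modification, the Robin Hood rule of Celis, Larson and Munro \cite{CLM}, settles each collision in favor of the key that has travelled farther. For linear probing this rule merely rearranges the keys among the same slots, and the resulting displacements were determined by Janson \cite{Janson} and Viola \cite{Viola}. Here we determine what happens when the two modifications are combined.

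Consider a circle $\Z/n\Z$ of spots and $m<n$ cars with independent uniform preferences. Fix \emph{offsets} $0=r_0<r_1<\cdots$ of one of the following kinds:
\begin{itemize}
\item $r_j=P(j)$, where $P$ is an integer-valued polynomial of degree $d\ge1$ whose values have greatest common divisor $1$, such as $j^2$ or $j(j+1)/2$;
\item $r_j=\lfloor j^d\rfloor$, where $d>1$ is not an integer.
\end{itemize}
In both cases $r_j\sim\alpha j^d$ for some $\alpha>0$. A car with preference $h$ probes the spots $h+r_0,h+r_1,\dots$, and its \emph{displacement} is its current offset. It parks if the probed spot is empty. Otherwise the car with the larger displacement keeps the spot, ties being broken by a fixed order on the cars, and the other car moves to its own next offset. To guarantee termination we replace the offsets that are at least $n$ by $n,n+1,n+2,\dots$. (We will see that these are almost never reached.) A \emph{search} for a car, which may or may not be in the lot, follows the offsets from that car's preference. It stops on finding the car, an empty spot, or an occupant who would lose to the car.

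Rigorous results on quadratic probing are recent, and concern mainly the first-come rule, under which a parked car never moves. Write $\eps=1-m/n$. Constant expected insertion time was proved up to load $0.089$ by Kuszmaul and Xi \cite{KX} and up to load $0.3761$ by Guo, Pettie and Wan \cite{GPW1}, who later obtained $O(\eps^{-2})$ for all offset sequences \cite{GPW2}. Hu, Kuszmaul, Liang, Walzer, Yu and Zhou \cite{HKL2} proved the bound $\eps^{-1-o(1)}$ for square offsets, prime $n$ and $\eps>1/\sqrt{\log n}$. With nonlinear offsets the Robin Hood rule changes the set of occupied spots, so these theorems do not describe it.

The authors of \cite{HKL2} posed three questions about quadratic probing in \cite{HKL1}. Does the Robin Hood rule speed up unsuccessful searches? Does it even out successful searches without changing their average? What is the effect of using offsets of another degree $d$? They treated a \emph{smoothed} model in which every car draws its own random offsets, and there they found a Robin Hood search cost of $\Theta(\eps^{-1/d})$. They explained this by a partial return of the clustering of linear probing, and they left tight bounds for the deterministic sequences open. We settle the Robin Hood case of this problem, with exact constants.

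Let $a(I)$ be the number of preferences in an interval $I$ of spots, and put
\begin{equation}\label{queue}
Q(h)=\max_{0\le k<n}\bigl(a((h-k,h])-k\bigr),\qquad \Lambda=\min(1/\eps,\sqrt n).
\end{equation}
Then $Q(h)$ is the number of cars that drive past spot $h$ in \emph{ordinary} parking, and $\Lambda$ is its typical size in a crowded lot.

\begin{theorem}\label{main}
Let $c=1/(600d)$. For every $A>0$ there is a constant $C_A$, depending only on $A$ and the offsets, such that the following holds for all $1\le m<n$ and every spot $h$. With probability at least $1-C_A\Lambda^{-A}$, every search from $h$, successful or not, stops at an offset $D$ with
\[
|D-Q(h)|\le\Lambda^{1-c}.
\]
\end{theorem}

Thus the offsets affect the number of probes but, to first order, not the distance travelled. For square offsets we deduce that the number $T$ of probes in either kind of search satisfies
\begin{equation}\label{squares}
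\ER(T)\sim\int_0^\infty\exp\bigl(-2\eps u^2-2u^4/n\bigr)\,du\qquad(\Lambda\to\infty),
\end{equation}
which is asymptotic to $\sqrt{\pi/(8\eps)}$ when $\eps\gg n^{-1/2}$. Under the first-come rule an unsuccessful search takes at least of order $1/\eps$ probes, while averaging the bound of \cite{HKL2} gives $\eps^{-o(1)}$ for a successful one. So for quadratic probing itself the first question has the answer yes and the second has the answer no, as the smoothed model predicted.

Ordinary parking obeys a principle on which Kenyon and Yin \cite{KY} base their parking function shuffle and their formulas for generalized parking functions. A spot that no car attempts cuts the lot into pieces that do not interact, and between two such spots the queue is a simple function of the preferences. For polynomial offsets the principle fails, since cars jump over empty spots. We show that the Robin Hood rule restores it approximately: only $\Lambda^{1-c}$ cars cross an empty spot. The proof plays the priority rule against the expansion of the probe graph, an idea familiar from the halvers of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}. The conclusion is akin to resource pooling for queues in heavy traffic (Harrison and L\'opez, \cite{HL}).

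Section \ref{comb} collects the ingredients. We recall the law of the ordinary queue (Proposition \ref{classical}), reduce the comparison with it to the flux across empty spots (Lemma \ref{cut}), and isolate the two properties of the offsets that we use (Lemma \ref{offsets}). In Section \ref{random} we fix a likely event (Proposition \ref{regular}), after which the argument is deterministic. No car parks far ahead of the flux (Proposition \ref{top}), and no spot stays free far behind it (Proposition \ref{bottom}). Theorem \ref{main} follows by iterating these two statements. We then derive the law of the search cost for every degree (Theorem \ref{cost}) and a Brownian excursion limit for a lot with one empty spot (Corollary \ref{excursion}).

We write $X\lesssim Y$ for $X\le CY$ with $C$ depending only on the offsets, and $X\asymp Y$ if also $Y\lesssim X$. We put $e(\theta)=e^{2\pi i\theta}$ and let $\|\theta\|$ be the distance from $\theta$ to $\Z$. Note that $\Lambda^{-2}\le\eps\le\Lambda^{-1}$.

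\section{Queues, flux, and offsets}\label{comb}

\subsection{Classical results}
In ordinary parking on the circle, $Q(h)=\max(Q(h-1)+a(h)-1,0)$. By Pollak's argument, cutting the circle at a random empty spot gives a uniform parking function with $m$ cars and $n-1$ spots; see \cite[Section 2]{KY}. The following facts about $Q$ are standard, and we include a short derivation.

\begin{proposition}\label{classical}
We have $\PR(Q(0)\ge x)\lesssim e^{-x/\Lambda}$. If $\Lambda\to\infty$, $\eps\Lambda\to b_1$ and $\Lambda^2/n\to b_2$, then for every $x\ge0$,
\[
\PR(Q(0)>x\Lambda)\to\exp(-2b_1x-2b_2x^2).
\]
\end{proposition}

\begin{proof}
Let $S_k=a((-k,0])-k$. If $\Lambda=\sqrt n$, the tail bound follows from the Dvoretzky--Kiefer--Wolfowitz inequality. Otherwise take a Poisson$(m)$ number of cars, which lowers the probability of an increasing event by at most a factor of $2$. Then $S_k$ is a random walk for $k<n$, and
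\[
\log\ER(e^{\eps S_1})=(1-\eps)e^\eps-1\le-\eps^2/2.
\]
The maximal inequality for supermartingales gives, in the original model,
\[
\PR(Q(0)\ge x)\le2e^{-\eps x},\qquad \PR(S_k\ge0\text{ for some }k\ge s/\eps^2)\le2e^{-s/2}.
\]

If $b_2>0$, then $\eps\sqrt n$ has a finite limit $b$, and $S_{\lfloor un\rfloor}/\sqrt n$ converges to a Brownian bridge minus $bu$. The maximum of this process exceeds $x$ with probability $e^{-2x(x+b)}$. If $b_2=0$, then $\Lambda=1/\eps$ eventually. The first $s/\eps^2$ spots form a vanishing fraction of the circle, so their counts are close to independent Poisson variables in total variation. Hence $\eps S_{\lfloor u/\eps^2\rfloor}$ converges on compact sets to a Brownian motion minus $u$, whose maximum exceeds $x$ with probability $e^{-2x}$. The last display controls the remaining values of $k$.
\end{proof}

\subsection{The flux}
Let $\RR$ be the set of offsets in use, including $n,n+1,\dots$. A probed spot is never empty again, so every displacement is less than $2n$. We unroll the circle: a car with preference $h$ and final displacement $D$ is replaced by copies with preferences $h+kn$ and spots $h+kn+D$, for $k\in\Z$. The \emph{path} of a car is the interval from its preference to its spot. Let $H(y)$ be the displacement of the car at spot $y$, with $H(y)=-1$ if $y$ is empty.

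The displacement of the occupant of a spot can only increase while the cars park. This gives the one property of the Robin Hood rule that we need:
\begin{equation}\label{stable}
\text{if a car has preference $h$ and displacement $D$, then $H(h+r)\ge r$ for all $r\in\RR$ with $r\le D$.}
\end{equation}
In other words, every spot that a car has probed holds a car whose preference is no larger. Every search from $h$ stops at an offset between
\[
D_-(h)=\min\{r\in\RR:H(h+r)\le r\}\quad\text{and}\quad D_+(h)=\min\{r\in\RR:H(h+r)<r\}.
\]

Let $O_h$ be the set of spots $y>h$ that hold a car with preference at most $h$, and define the \emph{flux} $\Phi(h)=|O_h|$. Counting arrivals and departures gives
\begin{equation}\label{flux}
\Phi(y)=\Phi(y-1)+a(y)-1+\one\{y\text{ is empty}\}.
\end{equation}
In particular, $y+\Phi(y)$ is non-decreasing.

\begin{lemma}\label{cut}
If $z$ is the last empty spot with $z\le h$, then $Q(h)\le\Phi(h)\le Q(h)+\Phi(z-1)$.
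\end{lemma}

\begin{proof}
Summing \eqref{flux} gives $\Phi(h)\ge a((h-k,h])-k$ for all $k$, which is the lower bound. It also gives $\Phi(h)=\Phi(z)+a((z,h])-(h-z)$, where $h-z<n$. Finally $a(z)=0$, so $\Phi(z)=\Phi(z-1)$.
\end{proof}

\begin{example}
Take square offsets, $n=12$, and preferences $(1,1,1,2,5)$. The cars occupy the spots $1,2,5,3,6$, and one of them jumps over the empty spot $4$. At the spots $1,\dots,6$ the queue is $2,2,1,0,0,0$ and the flux is $2,2,1,1,1,0$.
\end{example}

\subsection{The offsets}
Put $\beta=1/(10d)$. For $r\in\RR$ let $g(r)$ be the gap between $r$ and the next element of $\RR$.

\begin{lemma}\label{offsets}
We have $g(r)\lesssim(1+r)^{1-2\beta}$. There is $\kappa>0$, independent of $n$, such that the following holds for all large $x$. Let $J\subset[x,2x]$ be an interval of at least $x^{1-\beta}$ integers that lies in $[0,n)$ or in $[n,\infty)$, and let $B=\RR\cap J$. Then
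\begin{equation}\label{gap}
\Bigl|\frac1{|B|}\sum_{r\in B}e(\theta r)\Bigr|\le1-\kappa\qquad\text{whenever }\|\theta\|\ge\frac1{\kappa|J|}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $g$ is clear, and so is \eqref{gap} when $J\subset[n,\infty)$. Otherwise $B=\{r_j:j_0<j\le j_0+L\}$ with $j_0^{0.9}\lesssim L\lesssim j_0$ and $|J|\asymp j_0^{d-1}L$.

Suppose that $r_j=P(j)$ and that the average has modulus at least $1/2$. Let $\Delta$ be the forward difference. By Weyl's theorem in the form of Green and Tao \cite[Proposition 4.3]{GT}, there is a positive integer $q\lesssim1$ with
\[
\|q\theta\,\Delta^kP(j_0)\|\lesssim L^{-k},\qquad1\le k\le d.
\]
Since $\Delta^dP$ is a fixed positive integer, the case $k=d$ gives $\theta=\rho+\xi$ with $\rho$ a rational of bounded denominator and $|\xi|\lesssim L^{-d}$. Enlarging $q$, we may assume that $q\rho\in\Z$.

We claim that $|\xi|j_0^{d-k}\lesssim L^{-k}$ for $k=d,\dots,1$. If this holds for $k+1\ge2$, then $|q\xi\Delta^kP(j_0)|\lesssim j_0L^{-2}=o(1)$. This number therefore equals its distance to $\Z$, which gives the claim for $k$. Thus $|\xi|\lesssim1/|J|$, and for small $\kappa$ the hypothesis on $\theta$ forces $\rho\notin\Z$. The sequence $e(\rho P(j))$ is periodic, and it is non-constant because $P(0)=0$ and the values of $P$ are coprime. Only finitely many such sequences occur, so their means have modulus at most $1-2\kappa$ if $\kappa$ is small. Since $e(\xi P(j))$ changes by $O(1/L)$ per step, \eqref{gap} follows.

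Suppose now that $r_j=\lfloor j^d\rfloor$, and take $|\theta|\le1/2$. Fix an integer $p\ge1$ and consider the average of $e(p\theta j^d)$. If the derivative of the phase is at most $1/2$ in modulus throughout, the Kusmin--Landau inequality \cite[Theorem 2.1]{GK} bounds the average by $O(1/(|\theta||J|))=O(\kappa)$. If not, there is $2\le k\le d+2$ for which $\lambda=p|\theta|j_0^{d-k}$ lies in $[j_0^{-3/2},j_0^{-1/2}]$. The $k$th derivative of the phase has order $\lambda$, so van der Corput's estimate \cite[Theorems 5.9, 5.11 and 5.13]{Ti} bounds the average by a constant times
\[
\lambda^{1/(2^k-2)}+L^{-4/2^k}\lambda^{-1/(2^k-2)}=o(1).
\]
By the Erd\H os--Tur\'an inequality, for small $\kappa$ and large $x$, at least a quarter of the points $\theta j^d$ modulo $1$ lie outside any given arc of length $2/3$. If \eqref{gap} failed, all but an $O(\kappa)$ fraction of the points $\theta r_j$ would lie in an arc of length $1/6$. The corresponding points $\theta j^d=\theta r_j+\theta\{j^d\}$ would lie in an arc of length $2/3$, a contradiction.
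\end{proof}

\section{Properties of random Robin Hood tables}\label{random}

\subsection{Regular preferences}
We begin with a crude bound on displacements. Put $K=4/\beta$.

\begin{lemma}\label{crude}
Let $nu(x)$ be the expected number of cars on the circle with displacement at least $x$. Then $u(x)\lesssim\exp(-x^{\beta/3})$ for all $x\ge\Lambda^K$.
\end{lemma}

\begin{proof}
We may assume that $x$ is large and $x<2n$. Then $\eps=1/\Lambda\ge x^{-\beta/4}$. Split $[x/2,x)$ into $\asymp x^\beta$ intervals of length $\asymp x^{1-\beta}$. Let $[x',x'')$ be one of them. It contains $L\gtrsim x^\beta$ offsets, which are distinct modulo $n$. Let $\deg(y)=\sum_ra(y-r)$, summed over these offsets. This is a binomial variable with mean $(1-\eps)L$.

By \eqref{stable}, a car with displacement at least $x''$ reaches, through these offsets, $L$ spots with $H\ge x'$. Double counting gives
\[
L\cdot\#\{\text{cars with }D\ge x''\}\le(1-\eps/2)L\cdot\#\{\text{cars with }D\ge x'\}+\sum_y\bigl(\deg(y)-(1-\eps/2)L\bigr)_+ .
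\]
By Bernstein's inequality, $u(x'')\le(1-\eps/2)u(x')+O(e^{-c'\eps^2L})$ for an absolute constant $c'>0$. Iterate over the intervals and use $\eps x^\beta\ge\eps^2x^\beta\ge x^{\beta/2}$.
\end{proof}

From now on $\Lambda$ is large. We set
\[
\ell=\log^2\Lambda,\qquad M_0=\min(\lceil\Lambda^K\rceil,2n),\qquad N=\lceil\Lambda^{K+3}\rceil,\qquad W=[-\Lambda N,\Lambda N]\cap\Z.
\]
For finite sets $Y$ of spots and $B$ of offsets, let $f_{Y,B}(h)=|Y\cap(h+B)|/|B|$. This function takes values in $[0,1]$, and its sum over $h\in\Z$ is $|Y|$.

\begin{proposition}\label{regular}
For every $A$, the following statements all hold with probability $1-O_A(\Lambda^{-A})$.
\begin{enumerate}
\item[(R1)] Every car whose path meets $W$ has displacement at most $M_0$, and $Q\le\Lambda\ell$ on $W$.
\item[(R2)] Every interval $I\subset W$ has $|a(I)-(1-\eps)|I||\le\ell\sqrt{|I|}$.
\item[(R3)] For all $y\in W$ and integers $1\le x\le3M_0$,
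\[
\Bigl|\sum_{r\in\RR,\,r<x}g(r)a(y-r)-x\Bigr|\le\eps x+\ell x^{1-\beta}.
\]
\item[(R4)] Let $J\subset[0,3M_0]$ be an interval with $|J|<n$ such that $B=\RR\cap J$ has at least $\Lambda^\beta$ elements. For every $Y\subset W$, the function $f=f_{Y,B}$ satisfies
\[
\sum_ha(h)f(h)\ge(1-\Lambda^{-\beta/4})|Y|,\qquad\sum_ha(h)f(h)^2\le\sum_hf(h)^2+\Lambda^{-\beta/4}|Y|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The expected number of cars violating (R1) is at most $\sum_{x>M_0}(|W|+x)u(x)$. So (R1) follows from Lemma \ref{crude} and Proposition \ref{classical}.

There are only $\Lambda^{O(1)}$ choices of $I$, $y$, $x$ and $J$, so we may fix them. Statement (R2) is Bernstein's inequality, since full periods contribute no fluctuation. In (R3) the $m$ original cars contribute independent terms of size $O(x^{1-2\beta})$. The total has mean $(1-\eps)x+O(x^{1-2\beta})$ and variance $O(x^{2-2\beta})$, and Bernstein's inequality applies again. The first part of (R4) follows from the Chernoff bound for the binomial variables $\sum_{r\in B}a(y-r)$, $y\in W$.

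For the second part, let $\phi_h\in\mathbb R^W$ be $|B|^{-1/2}$ times the indicator of $(h+B)\cap W$. Let $\Pi_i=\sum_h\phi_h\phi_h^{\mathsf T}$, summed over the preferences of the copies of the $i$th car. These vectors have disjoint supports, so $0\preceq\Pi_i\preceq\mathrm{Id}$. The matrices $\Pi_i$ are independent, and
\[
\sum_i\ER(\Pi_i^2)\preceq\sum_i\ER(\Pi_i)\preceq\sum_{h\in\Z}\phi_h\phi_h^{\mathsf T}\preceq|B|\,\mathrm{Id}.
\]
By the matrix Bernstein inequality \cite[Theorem 1.4]{Tropp}, the largest eigenvalue of $\sum_i(\Pi_i-\ER(\Pi_i))$ exceeds $s$ with probability at most $|W|\exp(-s^2/(2|B|+2s/3))$. Take $s=\Lambda^{-\beta/4}|B|$, and evaluate the quadratic form at $\one_Y$, using $\langle\phi_h,\one_Y\rangle^2=|B|f(h)^2$.
\end{proof}

\subsection{Sets that do not expand}
Until the end of the proof of Theorem \ref{main} we assume (R1)--(R4). We also fix an integer $M\in[\Lambda,M_0]$ and a number $R\le\Lambda N/2$ such that
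\begin{equation}\label{hyp}
\text{every car whose path meets $[-R,R]$ has displacement at most $M$.}
\end{equation}
In particular $\Phi\le M$ on $[-R,R]$. For a parameter $\delta$ with $\Lambda^{-\beta/10}\le\delta\le\Lambda^{-\beta/50}$, put
\[
w=\lfloor\delta^4M\rfloor,\qquad v=\lfloor\delta w\rfloor,\qquad\tau=\lceil\ell\delta^{-2}\rceil.
\]
These choices give $\tau w\le\delta M$, $\tau M=o(N)$ and $(1+\delta^2)^\tau>N$. Also $v\gtrsim M\Lambda^{-\beta/2}$, so all gaps $g(r)$ with $r\le3M$ are $o(v)$. From (R2), for spots and intervals in $W$,
\begin{equation}\label{count}
a(h)\le2\ell,\qquad\tfrac12v\le a(I)\le2v\ \text{ if }|I|=v,\qquad|a(I)-|I||\le\delta M\ \text{ if }|I|\le4\tau M.
\end{equation}
From (R3), for $y\in W$ and integers $0\le x<x'\le3M$ with $x'-x\ge v$,
\begin{equation}\label{weight}
\tfrac12(x'-x)\le\sum_{r\in\RR\cap[x,x')}g(r)a(y-r)\le2(x'-x).
\end{equation}
Partition $\Z$ into intervals of length $v$, called \emph{cells}. Let $\bar\varphi$ denote the function obtained by averaging $\varphi$ over each cell.

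\begin{lemma}\label{expand}
For every integer $x\in[\delta M,2M]$ there is a set $B\subset\RR\cap[x,x+w)$ such that, for every $Y\subset W$, the function $f=f_{Y,B}$ satisfies
\begin{equation}\label{moments}
\sum af\ge(1-\delta^2)|Y|,\qquad\sum af^2\le\sum f^2+\delta^2|Y|.
\end{equation}
Moreover, if $\sum f^2\ge(1-4\delta^2)|Y|$, then $\sum(\varphi-\bar\varphi)^2\lesssim\delta^2|Y|$ both for $\varphi=\one_Y$ and for $\varphi=f$.
\end{lemma}

\begin{proof}
Choose an interval $J\subset[x,x+w)$ of length at least $w/2$ that lies in $[0,n)$ or in $[n,\infty)$, and let $B=\RR\cap J$. Then $x^{1-\beta}\le|J|<n$, $J\subset[x,2x]$, and $|B|\gtrsim\delta^4M^{2\beta}$, which exceeds $\Lambda^\beta$. So \eqref{gap} and (R4) apply, and (R4) gives \eqref{moments}.

By Parseval's identity and \eqref{gap},
\[
\kappa\int_{\|\theta\|\ge2/(\kappa w)}|\widehat{\one_Y}(\theta)|^2\,d\theta\le|Y|-\sum f^2\le4\delta^2|Y|.
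\]
Both choices of $\varphi$ satisfy $|\widehat\varphi|\le|\widehat{\one_Y}|$. Hence for $1\le s\le v$,
\[
\sum_h(\varphi(h+s)-\varphi(h))^2\le\int|\widehat{\one_Y}(\theta)|^2|e(s\theta)-1|^2\,d\theta\lesssim\bigl(\delta^2+(v/w)^2\bigr)|Y|\lesssim\delta^2|Y|.
\]
The sum $\sum(\varphi-\bar\varphi)^2$ is at most the average of the left side over $1\le s\le v$.
\end{proof}

\subsection{Long displacements}
A car that travels far has lost to many other cars that travelled almost as far. These in turn have lost to more, until nearly all cars from some cell are involved. This forces the flux to be large.

\begin{proposition}\label{top}
If $|h|\le R-N$, then $O_h\subset(h,h+\Phi(h)+8\delta M]$. Consequently at most $8\delta M$ spots of $(h,h+\Phi(h)]$ lie outside $O_h$.
\end{proposition}

\begin{proof}
Since $y+\Phi(y)$ is non-decreasing, it is enough to show that a car with preference $h_0\in[h-M,h]$ and displacement $D_0$ has $D_0\le\Phi(h_0)+8\delta M$. We may assume $D_0>2\delta M$. Everything below takes place within distance $O(\tau M)$ of $h$, so \eqref{hyp} applies.

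For $0\le i\le\tau$ put $x_i=D_0-iw\ge\delta M$. Let $X_i$ be the set of cars with preference in $[h_0-iM,h_0]$ and displacement at least $x_i$. These sets are non-empty and increasing. Also $|X_\tau|\le N$, because distinct cars occupy distinct spots. So for some $i<\tau$,
\[
|X_{i+1}|\le(1+\delta^2)|X_i|.
\]
Let $Y$ be the set of spots occupied by $X_{i+1}$. Take $B\subset[x_{i+1},x_i)$ from Lemma \ref{expand}, and let $f=f_{Y,B}$. If a car of $X_i$ has preference $h'$ and $r\in B$, then by \eqref{stable} the occupant of $h'+r$ has displacement in $[r,M]$. Its preference thus lies in $[h'-M,h']$, and it belongs to $X_{i+1}$. Hence $f(h')=1$.

Let $b(h')$ be the number of cars with preference $h'$ that are not in $X_i$. By \eqref{moments},
\[
(1-\delta^2)|Y|+\sum bf^2\le|X_i|+\sum bf^2=\sum af^2\le\sum f^2+\delta^2|Y|.
\]
Since $\sum f^2\le|Y|$, we get $\sum bf^2\le2\delta^2|Y|$ and $\sum f^2\ge(1-2\delta^2)|Y|$. Lemma \ref{expand} now gives $\sum(f-\bar f)^2\lesssim\delta^2|Y|$. It follows, using $b\le2\ell$, that
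\[
\sum\bar f^{\,2}\ge|Y|/2,\qquad\sum b\bar f^{\,2}\le2\sum bf^2+4\ell\sum(f-\bar f)^2\lesssim\ell\delta^2|Y|.
\]
As $\ell\delta=o(1)$, some cell $I=(z-v,z]$ on which $\bar f\ne0$ has $\sum_Ib<\delta v$. By \eqref{count} this cell contains the preference of a car of $X_i$, so $h_0-\tau M\le z<h_0+v$.

We next bound $\Phi(z)$ from below. Let $F$ be the set of spots in $(z,z+x_i-v]$ that are not in $O_z$. Suppose that a car has preference $h'\in I$ and that $h'+r\in F$ for some $r\in\RR$. Then $r<x_i$, so by \eqref{stable} the car is not in $X_i$. Give each such pair (car, $r$) the weight $g(r)$. By \eqref{weight}, each spot of $F$ accounts for weight at least $v/2$. Each of the fewer than $\delta v$ cars involved accounts for at most $\sum_{r<M}g(r)\le2M$. Thus $|F|\le4\delta M$, and
\[
\Phi(z)\ge x_i-v-4\delta M\ge D_0-6\delta M.
\]
Finally we use \eqref{flux} and \eqref{count}. If $z\le h_0$ they give $\Phi(h_0)\ge\Phi(z)-\delta M$, and otherwise they give $\Phi(h_0)\ge\Phi(z)-2v$. This proves the first assertion. The second follows because $|O_h|=\Phi(h)$.
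\end{proof}

\subsection{Unattempted spots}
We now fix $\delta=\Lambda^{-\beta/50}$, and let $w$, $v$ and $\tau$ refer to this value. Proposition \ref{top} remains available with the smaller parameter $\delta^5$. It shows that empty spots cannot make the flux grow quickly.

\begin{lemma}\label{slow}
If $|h|\le R-2N$ and $h-4\tau M\le h'\le h$, then $\Phi(h)\le\Phi(h')+3\delta M$.
\end{lemma}

\begin{proof}
Let $z$ be the last point of $[h',h]$ with $\Phi(z)\le\delta M$, or $z=h'$ if there is none. For $y\in(z,h]$ we have $\Phi(y)>\delta M$. By Proposition \ref{top} with parameter $\delta^5$, the interval $(y,y+\delta M]$ then contains at most $8\delta^5M$ empty spots. So $(z,h]$ contains $O(1+\tau\delta^4M)=o(\delta M)$ empty spots. Now sum \eqref{flux} over $(z,h]$ and use \eqref{count}.
\end{proof}

The next statement is dual to Proposition \ref{top}. Its case $y_0=h+1$ says that an empty spot almost cuts the lot in two.

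\begin{proposition}\label{bottom}
If $|h|\le R-2N$, $y_0>h$ and $y_0\notin O_h$, then $\Phi(h)\le y_0-h+11\delta M$.
\end{proposition}

\begin{proof}
We may assume $y_0-h\le M$. For $0\le i\le\tau$ put
\[
x_i=\max(y_0-h,\lceil\delta M\rceil)+iw,\qquad Y_i=\{y\in[y_0-2iM,y_0]:H(y)<x_i\}.
\]
Then $\delta M\le x_i\le2M$. The sets $Y_i$ are increasing, contain $y_0$, and have at most $N$ elements. So for some $i<\tau$ we have $|Y_{i+1}|\le(1+\delta^2)|Y_i|$. Put $Y=Y_i$, take $B\subset[x_i,x_{i+1})$ from Lemma \ref{expand}, and let $f=f_{Y,B}$.

Suppose that a car has preference $h'$ with $f(h')>0$, say $h'+r\in Y$ with $r\in B$. Then $H(h'+r)<r$, so by \eqref{stable} the car has displacement less than $r$. Its spot therefore belongs to $Y_{i+1}$. By \eqref{moments},
\[
(1+\delta^2)|Y|\ge\sum a\,\one\{f>0\}\ge\sum a(2f-f^2)\ge(2-3\delta^2)|Y|-\sum f^2.
\]
Thus $\sum f^2\ge(1-4\delta^2)|Y|$. If $\rho_I$ denotes the density of $Y$ in a cell $I$, Lemma \ref{expand} gives
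\[
\sum_I\rho_I(1-\rho_I)\lesssim\delta^2\sum_I\rho_I.
\]
Hence there is a cell $I=(z,z+v]$ with $|I\setminus Y|\le\delta v$. Put $h_1=z-x_i$. Since $I$ meets $Y$, we have $h-4\tau M\le h_1\le h$. No spot of $I\cap Y$ lies in $O_{h_1}$.

Consider the cars with preference at most $h_1$ that park beyond $I$. By \eqref{stable}, every spot of $I$ probed by such a car lies in $O_{h_1}$, and hence in $I\setminus Y$. Give a probe at offset $r$ the weight $g(r)$. As the gaps are $o(v)$, the probes of each of these cars inside $I$ have total weight at least $v/2$. By \eqref{weight}, each spot receives weight at most $2M$. So there are at most $4\delta M$ such cars, and
\[
\Phi(h_1)\le(z+v-h_1)+4\delta M=x_i+v+4\delta M\le y_0-h+8\delta M.
\]
Lemma \ref{slow} completes the proof.
\end{proof}

We can now prove the theorem stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By rotation, it suffices to treat the spot $0$. We may assume that $\Lambda$ is large and that (R1)--(R4) hold. Suppose \eqref{hyp}, and let $|h|\le R-4N$. There is an empty spot in $(h-N,h]$, since otherwise \eqref{flux} and (R2) would give
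\[
\Phi(h)\le M-\eps N+\ell\sqrt N<0.
\]
If $z$ is the last one, then $\Phi(z-1)\le1+11\delta M$ by Proposition \ref{bottom}. Lemma \ref{cut} yields $Q(h)\le\Phi(h)\le Q(h)+12\delta M$.

If $r>0$ is an offset with $h+r\notin O_h$, then $H(h+r)<r$. Proposition \ref{top} and the bound on the gaps therefore give $D_+(h)\le\Phi(h)+9\delta M$. On the other side, $h+D_-(h)\notin O_{h-1}$, so Proposition \ref{bottom} gives $D_-(h)\ge\Phi(h-1)-1-11\delta M$. Also $\Phi(h-1)\ge\Phi(h)-2\ell$. Altogether,
\begin{equation}\label{sandwich}
Q(h)-21\delta M\le D_-(h)\le D_+(h)\le Q(h)+21\delta M\qquad\text{for }|h|\le R-4N.
\end{equation}

A car with preference $h$ has displacement less than $D_+(h)$. So by \eqref{sandwich} and (R1), hypothesis \eqref{hyp} for $(M,R)$ implies \eqref{hyp} for $(\lceil\Lambda\ell+21\delta M\rceil,R-5N)$. By (R1) it holds for $(M_0,\Lambda N/2)$. Since $\delta$ is a fixed negative power of $\Lambda$, a bounded number of iterations leads to $M\le2\Lambda\ell$ with $R\ge4N$. Then \eqref{sandwich} holds at $h=0$ with error at most $42\ell\Lambda^{1-\beta/50}\le\Lambda^{1-\beta/60}$.
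\end{proof}

If $n<\Lambda^K$, Theorem \ref{main} holds at all spots simultaneously by a union bound. Together with Lemma \ref{crude} for $n\ge\Lambda^K$, this shows that the probability that any car reaches displacement $n$ decays faster than any power of $n$. Our convention for large offsets thus comes into play only on a negligible event.

\subsection{Search costs}

\begin{theorem}\label{cost}
Let $T$ be the number of probes in a search for a given car in the lot, or in an unsuccessful search from a given spot. Suppose that $n\to\infty$ and $\eps\to0$, at any relative rate, with $m<n$. Then, uniformly in $u\ge0$,
\[
\PR(T>u)=\exp\Bigl(-2\eps\alpha u^d-\frac{2\alpha^2u^{2d}}n\Bigr)+o(1),
\]
and
\[
\ER(T)\sim\int_0^\infty\exp\Bigl(-2\eps\alpha u^d-\frac{2\alpha^2u^{2d}}n\Bigr)du.
\]
In particular,
\[
\ER(T)\sim
\begin{cases}
\Gamma(1+\frac1d)\,(2\alpha\eps)^{-1/d}&\text{if }\eps\sqrt n\to\infty,\\[1mm]
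\Gamma(1+\frac1{2d})\,\bigl(n/(2\alpha^2)\bigr)^{1/(2d)}&\text{if }\eps\sqrt n\to0.
\end{cases}
\]
\end{theorem}

\begin{proof}
Passing to a subsequence, assume that $\eps\Lambda\to b_1$ and $\Lambda^2/n\to b_2$, so that $\max(b_1,b_2)=1$. Let $h$ be the spot from which the search starts, and let $\mathcal B_y$ be the event that the conclusion of Theorem \ref{main} fails at $y$.

For an unsuccessful search, $h$ is fixed. For a car in the lot,
\[
\PR(\mathcal B_h)=\frac nm\,\ER\bigl(a(0)\one_{\mathcal B_0}\bigr)\lesssim\PR(\mathcal B_0)^{1/2}.
\]
Removing that car changes $Q(h)$ by at most $1$ and makes the preferences independent of $h$. So in both cases $\PR(\mathcal B_h)=O_A(\Lambda^{-A})$ for every $A$, and $Q(h)$ has an exponential tail on the scale $\Lambda$ and the limit law of Proposition \ref{classical}.

When the search stops at an offset $D<n$, we have $D=r_{T-1}$. Since $r_j\sim\alpha j^d$, the difference $T/\Lambda^{1/d}-(Q(h)/(\alpha\Lambda))^{1/d}$ tends to $0$ in probability. The limit law is continuous, so the first assertion follows.

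It remains to check uniform integrability. Off $\mathcal B_h$ we have $T\lesssim(Q(h)+\Lambda)^{1/d}$ if $D<n$, and the event $Q(h)\ge n/2$ has probability $O(e^{-\sqrt n/2})$ while $T\le2n+1$ always. To handle $\mathcal B_h$, note that $T\le1+D$ for a car in the lot with displacement $D$. For an unsuccessful search, $T\lesssim1+D^*$, where $D^*$ is the largest displacement of a car whose path contains $h$ (or $0$ if there is none). Lemma \ref{crude} gives $\ER(T^2)\le\Lambda^{O(1)}$ in either case. By the Cauchy--Schwarz inequality, $\ER(T\one_{\mathcal B_h})\to0$.
\end{proof}

Taking $d=2$ and $\alpha=1$ gives \eqref{squares}. For the triangular offsets $j(j+1)/2$ the mean is asymptotic to $\sqrt{\pi/(4\eps)}$ when $\eps\gg n^{-1/2}$. Each car probes each of its offsets at most once, so the expected total work of filling the lot is asymptotic to $m\ER(T)$.

The case $m=n-1$ corresponds to classical parking functions. Here the Brownian excursion that describes their queue also describes the whole table.

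\begin{corollary}\label{excursion}
Let $m=n-1$, and let $T_i$ be the number of probes needed to find the $i$th car. Let $(E_s)_{0\le s\le1}$ be the standard Brownian excursion. Then, jointly in distribution,
\[
\frac{\sum_iT_i}{n^{1+1/(2d)}}\to\int_0^1(E_s/\alpha)^{1/d}\,ds,\qquad\frac{\max_iT_i}{n^{1/(2d)}}\to\max_s(E_s/\alpha)^{1/d}.
\]
\end{corollary}

\begin{proof}
Let $z$ be the spot left empty by ordinary parking. Read from $z$, the preferences form a uniform classical parking function. By Chassaing and Marckert \cite{CM}, $Q(z+\lfloor sn\rfloor)/\sqrt n$ converges in distribution to $E_s$ in the uniform topology. Moreover $a((z,z+k])=k+Q(z+k)$ for $k<n$, so the rescaled preferences become uniformly distributed on $[0,1]$. Since $\Lambda=\sqrt n$, Theorem \ref{main} holds at all spots simultaneously with probability tending to $1$. Hence a car with preference $h$ has $T_i=(Q(h)/\alpha)^{1/d}+o(n^{1/(2d)})$, uniformly and in probability. Both limits follow.
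\end{proof}

We have not tried to optimize the exponent $c$ in Theorem \ref{main}. The proof relies throughout on \eqref{stable}, and it does not apply to the opposite rule, under which the car that has travelled less keeps the spot. For that rule, \cite{HKL1} also asks whether square offsets give logarithmic search cost, and we do not answer that question here.

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Sorting in $c\log n$ parallel steps, \emph{Combinatorica} 3 (1983), 1--19.

\bibitem{CLM} P. Celis, P.-\AA. Larson and J. I. Munro, Robin Hood hashing, \emph{Proc. 26th IEEE FOCS} (1985), 281--288.

\bibitem{CM} P. Chassaing and J.-F. Marckert, Parking functions, empirical processes, and the width of rooted labeled trees, \emph{Electron. J. Combin.} 8 (2001), R14.

\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.

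\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

\bibitem{GPW1} Y. Guo, S. Pettie and C. Wan, A simple analysis of quadratic probing and other open addressing schemes, arXiv:2608.08013.

\bibitem{GPW2} Y. Guo, S. Pettie and C. Wan, A sharp analysis of fixed offset hash tables, arXiv:2610.31363.

\bibitem{HL} J. M. Harrison and M. J. L\'opez, Heavy traffic resource pooling in parallel-server systems, \emph{Queueing Systems} 33 (1999), 339--368.

\bibitem{HKL1} Y. Hu, W. Kuszmaul, J. Liang, S. Walzer, H. Yu and R. Zhou, Quadratic probing revisited: Smoothed analysis and the fall of Robin Hood, arXiv:2607.13247.

\bibitem{HKL2} Y. Hu, W. Kuszmaul, J. Liang, S. Walzer, H. Yu and R. Zhou, Quadratic probing insertions are $\eps^{-(1+o(1))}$ time, arXiv:2608.28512.

\bibitem{Janson} S. Janson, Individual displacements for linear probing hashing with different insertion policies, \emph{ACM Trans. Algorithms} 1 (2005), 177--213.

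\bibitem{KY} R. Kenyon and M. Yin, Parking functions: From combinatorics to probability, arXiv:2103.17180.

\bibitem{Knuth} D. E. Knuth, \emph{The Art of Computer Programming, Vol. 3: Sorting and Searching}, 2nd ed., Addison-Wesley, 1998.

\bibitem{KW} A. G. Konheim and B. Weiss, An occupancy discipline and applications, \emph{SIAM J. Appl. Math.} 14 (1966), 1266--1274.

\bibitem{KX} W. Kuszmaul and Z. Xi, Towards an analysis of quadratic probing, \emph{Proc. ICALP 2024}, LIPIcs 297, Article 103.

\bibitem{Maurer} W. D. Maurer, An improved hash code for scatter storage, \emph{Comm. ACM} 11 (1968), 35--38.

\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Tropp} J. A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{Viola} A. Viola, Exact distribution of individual displacements in linear probing hashing, \emph{ACM Trans. Algorithms} 1 (2005), 214--242.

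\end{thebibliography}

\end{document}
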